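\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand\cH{\mathcal H}
\newcommand\cN{\mathcal N}
\newcommand\cL{\mathcal L}
\newcommand\eps{\varepsilon}
\newcommand\Tr{\operatorname{Tr}}

\begin{document}
\title{The Remainder in Weyl's Law for Right-Angled Polygons and Translation Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The eigenvalues of a rectangle, and by the work of Lam\'e those of an equilateral triangle, are values of a quadratic form on a lattice. The remainder in Weyl's law is then a lattice point error. Its mean square size $\lambda^{1/2}$ and its distribution are described by theorems going back to Hardy, Cram\'er and Heath-Brown. For a polygon with diffracting corners, such as an L-shaped domain, there is no such formula for the eigenvalues.

We prove that the same laws nevertheless hold for almost every vertical stretch of any right-angled polygon, and of any translation surface. The remainder divided by $\lambda^{1/2}$ is represented in mean square by an explicit trigonometric series over the cylinders of periodic orbits. It has a limiting variance and a non-Gaussian limiting distribution. We also show that the variance of the number of eigenvalues in an interval is at most of Poisson order, up to logarithms, on every scale down to the mean level spacing.

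The proof rests on an algebraic remnant of separation of variables: the two operators which commute in a rectangle have, in all these domains, a commutator of {\it finite rank}.
\end{abstract}

\section{Introduction}

Detailed information about the high eigenvalues of a plane domain usually comes from an explicit solution. Dassios and Fokas [11] asked how much of the spectral theory of a domain can be constructed when the variables do not separate. They treated the equilateral triangle, where Green's identity combined with the symmetries of the domain leads to a closed system of algebraic relations. Here we take up their question for domains which have no known explicit solution, and whose billiard flow is not integrable. We construct the eigenvalue counting function, including its leading oscillating term.

We begin with the notation and the statements, and then describe the two techniques used in the proof. Earlier work is discussed in Section 7.

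\subsection{Notations and Standard Facts}

(i) A {\it translation surface} $X$ is a closed connected surface obtained from finitely many plane polygons by gluing pairs of sides by translations. We fix a non-empty finite set $\Sigma\subset X$ containing all cone points; the cone angles are multiples of $2\pi$. The derivatives $\partial_x,\partial_y$ are defined on $X\setminus\Sigma$, and $C_c^\infty(X\setminus\Sigma)$ is dense in $H^1(X)$. We write $H=-\Delta$ for the operator of the form $\int|\nabla u|^2$ on $H^1(X)$, and $H_0$ for $-\Delta$ in the plane.

(ii) A {\it right-angled polygon} is a bounded connected plane domain bounded by finitely many disjoint simple closed polygonal lines with sides parallel to the axes. We impose either the Dirichlet or the Neumann condition on the whole boundary.

(iii) $D$ denotes a right-angled polygon or a translation surface. In the first case four reflected copies of $D$ form a translation surface $X$, and we take for $\Sigma$ the set of corners. The reflections generate a group $G$ of order four. The eigenfunctions of $D$ are the eigenfunctions of $X$ which satisfy
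$$u\circ\sigma=e(\sigma)u,\qquad \sigma\in G, \eqno(1.1)$$
where the character $e$ equals $-1$ (Dirichlet) or $+1$ (Neumann) on both reflections. In the second case $X=D$ and $G$ is trivial.

(iv) A {\it saddle connection} is a straight segment which meets $\Sigma$ exactly at its two ends. The {\it holonomy} of a segment is its displacement vector. Each closed geodesic in $X\setminus\Sigma$ lies in a maximal cylinder $C\subset X\setminus\Sigma$ of parallel closed geodesics. We denote its area by $|C|$, the length of these geodesics by $\ell_C$, and their holonomy, for a chosen orientation, by $v_C$. Masur [23], [24] proved that $X$ contains a cylinder, and that it has $O(T^2)$ saddle connections of length at most $T$. Since every cylinder is bounded by saddle connections,
$$\#\{(C,k):\ k\ge1,\ k\ell_C\le T\}=O(T^2). \eqno(1.2)$$

(v) $\rho$ is a fixed even Schwartz function such that $\hat\rho(t)=\int\rho(u)e^{-itu}du$ is supported in $(-1,1)$ and equals $1$ on $[-\frac12,\frac12]$. We put $\rho_T(u)=T\rho(Tu)$. Convolution with $\rho_T$ preserves polynomials.

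(vi) $n_+(Y)$ is the dimension of the positive spectral subspace of a self-adjoint operator $Y$. It is monotone in $Y$, and a perturbation changes it by at most the rank of the perturbation. The notation $A\lesssim B$ means $A\le cB$, where $c$ may depend on $D$ and on fixed compact ranges of the parameters.

\subsection{Formulation of the Problem and of the Results}

For $h>0$ let $D_h$ and $X_h$ be the images of $D$ and $X$ under $(x,y)\mapsto(x,hy)$. Let $\lambda_j^2$, $\lambda_j\ge0$, be the eigenvalues of $D_h$, and define
$$N_h(\lambda)=\#\{j:\lambda_j<\lambda\},\qquad M_h(\lambda)=\frac{|D_h|}{4\pi}\lambda^2\mp\frac{|\partial D_h|}{4\pi}\lambda,\qquad R_h=N_h-M_h. \eqno(1.3)$$
The upper sign refers to the Dirichlet condition. The problem is to find $R_h$. For $\omega>0$ put
$$c_h(\omega)=\frac{\sqrt2}{|G|\,(\pi\omega)^{3/2}}\sum_{(C,k):\ k\ell_C=\omega}|C|, \eqno(1.4)$$
where $C$ runs over the cylinders of $X_h$ and $k$ over the positive integers.

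\paragraph{Theorem 1.1} {\it Let $D$ be any right-angled polygon or any translation surface. For almost every $h>0$,
$$\lim_{T\to\infty}\limsup_{\Lambda\to\infty}\frac1\Lambda\int_1^\Lambda\Big|\frac{R_h(\lambda)}{\sqrt\lambda}-\sum_{\omega\le T}c_h(\omega)\cos\Big(\omega\lambda-\frac{3\pi}4\Big)\Big|^2d\lambda=0, \eqno(1.5)$$
and
$$\int_0^\Lambda R_h(\lambda)^2d\lambda\sim\frac{\Lambda^2}4\sum_\omega c_h(\omega)^2,\qquad 0<\sum_\omega c_h(\omega)^2<\infty. \eqno(1.6)$$
Moreover, if $\lambda$ is uniformly distributed in $[1,\Lambda]$, then $R_h(\lambda)/\sqrt\lambda$ converges in law as $\Lambda\to\infty$. The limit $Y$ has positive variance and satisfies $\mathbb P(|Y|>x)\le e^{-cx^4}$ for some $c>0$ and all large $x$. In particular it is not Gaussian.}

\medskip
Thus the exponent $1/2$ of the circle problem is the exact mean square exponent for these domains. The second result concerns short intervals. An interval $[\lambda,\lambda+u]$ with $\lambda$ of order $\Lambda$ is expected to contain a number of the $\lambda_j$ of order $\Lambda u$.

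\paragraph{Theorem 1.2} {\it Let $D$ be as above and let $0<h_1<h_2$. For $\Lambda\ge3$ and $|u|\le\Lambda/2$,
$$\frac1\Lambda\int_{h_1}^{h_2}\!\!\int_\Lambda^{2\Lambda}|R_h(\lambda+u)-R_h(\lambda)|^2\,d\lambda\,dh\lesssim(1+\Lambda|u|)(\log\Lambda)^9. \eqno(1.7)$$}

For example, take $\Lambda=2^n$ and $u=n^{11}/\Lambda$, divide (1.7) by $(\Lambda u)^2$ and sum over $n$. It follows that for almost every $h$, Weyl's law holds in almost all intervals which are only $n^{11}$ mean spacings long.

\subsection{The Commutation Relation}

Let $\cH$ be the space of functions in $H^1(X)$ which have mean zero and satisfy (1.1), with the scalar product $(u,v)=\int\nabla u\cdot\nabla\bar v$. Define bounded self-adjoint operators $K$ and $Q$ on $\cH$ by
$$(Ku,v)=\int_Xu\bar v,\qquad (Qu,v)=\int_Xu_y\bar v_y. \eqno(1.8)$$
Thus $K=H^{-1}$ and $0\le Q\le1$. The $j$th eigenvalue of $K$ is $O(1/j)$, so $K$ is a Hilbert--Schmidt operator. On a plane wave of direction $\theta$ the operator $Q$ acts as $\sin^2\theta$. In a rectangle $K$ and $Q$ commute. In general we have the {\it commutation relation}
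$$\operatorname{rank}(KQ-QK)<\infty. \eqno(1.9)$$

For a large parameter $\Lambda$, and for $a>0$, $a+b>0$, put
$$\cN(a,b)=n_+(\Lambda^2K-a-bQ). \eqno(1.10)$$
The Rayleigh quotient of $D_h$ is $\int(|u_x|^2+h^{-2}|u_y|^2)/\int|u|^2$. Hence, apart from a possible zero eigenvalue,
$$N_h(\lambda)=\cN(a,b),\qquad a=\Lambda^2/\lambda^2,\quad b=a(h^{-2}-1). \eqno(1.11)$$

\subsubsection{The Rapid Oscillations via Sectors}

We cut the spectrum of $Q$, that is the set of directions, into two halves. It follows from (1.9) that the halves can be decoupled at the cost of only $O(\log^2\Lambda)$ eigenvalues. We repeat the bisection until the sectors have width about $1/\Lambda$. There are then about $\Lambda$ errors, far too many to be added in absolute value. However, the error made in a sector near $Q=q$ varies slowly along the lines $a+bq=\mathrm{const}$. Errors from different sectors are therefore almost orthogonal as functions of $(a,b)$. This gives Theorem 1.2 without any analysis of long billiard trajectories.

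\subsubsection{The Slow Oscillations via Periodic Orbits}

Theorem 1.2 allows us to replace $R_h$ by $R_h*\rho_T$, where $T$ is a power of $\log\lambda$. This function is determined by the wave equation up to time $T$, and we compute it using wave packets. Packets which pass close to a corner are split into two parts which miss the corner and a small third part.

\subsection{Organization of the Paper}

Relation (1.9) is proved in Section 2, and the decomposition into sectors is carried out in Section 3. Theorem 1.2 is proved in Section 4. The contribution of the periodic orbits is computed in Section 5, and Theorem 1.1 is proved in Section 6. Section 7 contains a comparison with earlier work and some open problems.

\section{The Commutation Relation}

Since $K$ and $Q$ commute with $G$, we may disregard the condition (1.1). Let $u,v\in H^1(X)$ have mean zero, and put $U=Ku$, $V=Kv$. Then
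$$((KQ-QK)u,v)=\int_Xu_y\bar V_y-\int_XU_y\bar v_y. \eqno(2.1)$$
Differentiating $-\Delta U=u$ gives $-\Delta U_y=u_y$ on $X\setminus\Sigma$, and similarly for $V$. Suppose that $U_y$ and $V_y$ belong to $H^1(X)$. By density these equations can then be tested against any element of $H^1(X)$. Both integrals in (2.1) equal $\int\nabla U_y\cdot\nabla\bar V_y$, and they cancel.

The only obstruction to this argument is located at the corners. Since $\int u_y=0$, there is $W\in H^1(X)$ of mean zero with $-\Delta W=u_y$. The function $U_y-W$ is square integrable, and it is harmonic on $X\setminus\Sigma$. Near a point of angle $2\pi n$ use the coordinate $\zeta$ given by $x+iy=\zeta^n$. The area element is $n^2|\zeta|^{2n-2}$ times that of the $\zeta$-plane. Expanding in a Fourier series in $\arg\zeta$, we see that the singular part of $U_y-W$ is a linear combination of
$$\log|\zeta|,\qquad \zeta^{-k},\quad\bar\zeta^{-k},\qquad 1\le k<n. \eqno(2.2)$$
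Its coefficients depend linearly on $u$. If they vanish at every point of $\Sigma$, then $U_y\in H^1(X)$.

Hence (2.1) vanishes for $u,v$ in a subspace $\cH_0$ of finite codimension. The commutator maps $\cH_0$ into the finite dimensional space $\cH_0^\perp$. We have proved:

\paragraph{Proposition 2.1} {\it The operator $KQ-QK$ has finite rank, bounded in terms of the cone angles of $X$.}

\section{The Analysis of the Commutation Relation}

In this section and the next, $\Lambda$ is large and $\cL=\log\Lambda$. The point $(a,b)$ ranges over a fixed compact convex subset $\Omega$ of the cone $\{a>0,\ a+b>0\}$. On such a set $a+bQ$ is bounded below by a positive constant, so $\cN\lesssim\Lambda^2$. We denote by $P_I$ the spectral projection of $Q$ for an interval $I$.

\subsection{The Decomposition into Sectors}

Let $2^n\le\Lambda<2^{n+1}$ and $\gamma=\Lambda^{-21}$. An interval of length $2^{-n-1}$ contains $\gtrsim\Lambda^{20}$ disjoint intervals $I$ of length $2\gamma$. The sum of $\|KP_I\|^2_{HS}$ over these is at most $\|K\|_{HS}^2$. We can therefore choose points $0=c_0<c_1<\dots<c_{2^n}=1$ such that
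$$|c_j-j2^{-n}|\le2^{-n-2},\qquad \|KP_{(c_j-\gamma,c_j+\gamma)}\|\lesssim\Lambda^{-10},\qquad 0<j<2^n. \eqno(3.1)$$
The {\it sectors} of level $k$, $0\le k\le n$, are the intervals $I=[c_{j2^k},c_{(j+1)2^k})$, the last one being closed. Their length is comparable to $2^{k-n}$. We denote the left endpoint of $I$ by $q_I$. Sectors of level $0$ are called {\it terminal}. Any other sector $I$ is the union of two sectors $I'<I''$ of the preceding level, which meet at a point $c$.

We now approximate the block $P_{I'}KP_{I''}$. Let $P_-$ and $P_+$ be the spectral projections for the parts of $I'$ and $I''$ at distance at least $\gamma$ from $c$. By (3.1), $Z=P_-KP_+$ differs from this block by $O(\Lambda^{-10})$. Let $A=c-Q$ on the range of $P_-$, and $B=Q-c$ on the range of $P_+$. Both have spectrum in $[\gamma,1]$, and
$$AZ+ZB=P_-(KQ-QK)P_+$$
has rank $O(1)$. For $p>0$ put
$$Z'=\frac{A-p}{A+p}\,Z\,\frac{B-p}{B+p}.$$
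Then
$$Z-Z'=2p\,(A+p)^{-1}(AZ+ZB)(B+p)^{-1}. \eqno(3.2)$$
Thus the ranks of $Z-Z'$ and of $AZ'+Z'B$ are at most the rank of $AZ+ZB$, and the step can be repeated. We use each of the values $p=1,\frac12,\frac14,\dots$, down to the first one below $\gamma$, exactly $\lceil10\cL\rceil$ times. For $x\in[\gamma,1]$ all the factors $|x-p|/(x+p)$ are at most $1$, and for some value of $p$ the factor is at most $1/3$. After these $O(\cL^2)$ steps the remaining operator has norm $O(\Lambda^{-10})$. Hence $P_{I'}KP_{I''}$ is within $O(\Lambda^{-10})$ of a block of rank $O(\cL^2)$.

Let $\tilde K$ be the self-adjoint operator obtained from $K$ by making this replacement, and its adjoint, for every non-terminal sector. Then
$$\|K-\tilde K\|\lesssim\Lambda^{-9}. \eqno(3.3)$$
Define
$$\cN_I(a,b)=n_+\big(P_I(\Lambda^2\tilde K-a-bQ)P_I\big),$$
$$\Phi_I=\cN_I\quad(I\mbox{ terminal}),\qquad \Phi_I=\cN_I-\cN_{I'}-\cN_{I''}\quad(I\mbox{ non-terminal}). \eqno(3.4)$$
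All these functions are $O(\Lambda^2)$, and the rank bound gives
$$|\Phi_I|\lesssim\cL^2\qquad(I\mbox{ non-terminal}). \eqno(3.5)$$
The sum of all the $\Phi_I$ is $\cN_{[0,1]}$. By (3.3), both $\cN_{[0,1]}(a,b)$ and $\cN(a,b)$ lie between the numbers $\cN(a\pm\eta,b)$, where $\eta=O(\Lambda^{-7})$. Since $\cN$ is monotone in $a$, their difference has $L^1$ norm $O(\eta\Lambda^2)$. It is also $O(\Lambda^2)$ pointwise, so
$$\Big\|\cN-\sum_I\Phi_I\Big\|_{L^2(\Omega)}\lesssim1. \eqno(3.6)$$

\subsection{The Terminal Sectors}

For a terminal sector put
$$m_I=\min\big\{\Lambda^{1/2},\,(q_I(1-q_I))^{-1/2}\big\}.$$
Summing over the terminal sectors we find
$$\sum m_I\lesssim\Lambda,\qquad\sum m_I^2\lesssim\Lambda\cL. \eqno(3.7)$$
We claim that, for $\alpha$ in a compact subset of $(0,\infty)$,
$$\#\{\mbox{eigenvalues of }\Lambda^2P_I\tilde KP_I\mbox{ in }[\alpha,\alpha+\Lambda^{-1}]\}\lesssim m_I\cL^3. \eqno(3.8)$$

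The sector $I$ is contained in $O(\cL)$ larger ones, so $(1-P_I)\tilde KP_I$ has rank $O(\cL^3)$. Let $F$ be the intersection of its kernel with the span of the eigenvectors counted in (3.8). It suffices to show that $\dim F\lesssim m_I\cL$.

For $u\in F$ we have, in the norm of $\cH$,
$$\|(\Lambda^2K-\alpha)u\|+\|(Q-q_I)u\|\lesssim\Lambda^{-1}\|u\|.$$
The first bound, paired with $u$, gives $\|\nabla u\|_{L^2}\lesssim\Lambda\|u\|_{L^2}$. By (1.8) the two bounds say that $\Delta u+\alpha^{-1}\Lambda^2u$ and $u_{yy}-q_I\Delta u$ are divergences of vector fields of norm $O(\|u\|_{L^2})$. Taking linear combinations,
$$u_{xx}+\kappa_1^2u=\operatorname{div}g_1,\qquad u_{yy}+\kappa_2^2u=\operatorname{div}g_2,\qquad\|g_i\|_{L^2}\lesssim\|u\|_{L^2}, \eqno(3.9)$$
where $\kappa_1^2=(1-q_I)\Lambda^2/\alpha$ and $\kappa_2^2=q_I\Lambda^2/\alpha$.

Fix a small $\beta>0$, and remove from $X$ the discs of radius $\beta/\Lambda$ about $\Sigma$. A Whitney decomposition covers the rest by the middle halves of $O(\cL)$ embedded Euclidean squares. These have sides parallel to the axes and of length at most $1$, and their overlap is bounded independently of $\beta$ and $\Lambda$. On such a square $S$, of side $d$, take $\chi\in C_c^\infty(S)$ equal to $1$ on the middle half, with $|\nabla^j\chi|\lesssim d^{-j}$. The function $v=\chi u$ satisfies
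$$v_{xx}+\kappa_1^2v=\operatorname{div}(\chi g_1)-\nabla\chi\cdot g_1+2(\chi_xu)_x-\chi_{xx}u,$$
and a similar equation in $y$. Let $v_k$, $k\in\mathbb Z^2$, be its coefficients in the orthonormal Fourier basis of $S$, and let $p_i=d\kappa_i/2\pi$. These equations give
$$\sum_k\Big(\frac{|k_1^2-p_1^2|+|k_2^2-p_2^2|}{1+|k|}\Big)^2|v_k|^2\lesssim\int_S(|u|^2+|g_1|^2+|g_2|^2). \eqno(3.10)$$
Call $k$ exceptional if the fraction in (3.10) is at most $1/\beta$. Then $|k|\lesssim1+|p|$, and the number of possible values of $k_i$ is
$$\lesssim\min\big\{(1+|p|)/p_i,\ (1+|p|)^{1/2}\big\},$$
with constants depending on $\beta$. Since $p_1=|p|\sqrt{1-q_I}$, $p_2=|p|\sqrt{q_I}$ and $|p|\lesssim\Lambda$, each square has $O(m_I)$ exceptional indices.

Suppose that $u\in F$ has mean zero on each removed disc, and that all its exceptional coefficients vanish. These are $O(m_I\cL)$ linear conditions. Poincar\'e's inequality on the discs, together with (3.10) on the squares, gives $\|u\|_{L^2}\le c\beta\|u\|_{L^2}$ with $c$ independent of $\beta$. For small $\beta$ this forces $u=0$, and (3.8) follows.

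On the range of $P_I$ we have $a+bQ=a+bq_I+O(\Lambda^{-1})$. Hence (3.8) implies
$$|\Phi_I(P)-\Phi_I(P')|\lesssim(1+\Lambda|P-P'|)\,m_I\cL^3,\qquad P,P'\in\Omega,\quad I\mbox{ terminal}. \eqno(3.11)$$

\subsection{The Dependence on the Parameters}

For an arbitrary sector $I$ put
$$V_I=\Lambda\cL^3\sum_{J\subset I,\ J\ \mathrm{terminal}}m_J. \eqno(3.12)$$
Since $\cN_I=\sum_{J\subset I}\Phi_J$, equations (3.5) and (3.11) show that the oscillation of $\cN_I$ on $\Omega$ is $O(V_I)$. Thus the positive measure $-\partial_a\cN_I$ has mass $O(V_I)$ in the interior of $\Omega$.

Let $w$ be the length of $I$. The operators $Q-q_I$ and $q_I+w-Q$ are non-negative on the range of $P_I$. Therefore
$$-(\partial_b-q_I\partial_a)\cN_I\qquad\mbox{and}\qquad-((q_I+w)\partial_a-\partial_b)\cN_I$$
are positive measures. Their sum is $-w\,\partial_a\cN_I$, so each has mass $O(wV_I)$. The same argument, with the same $q_I$ and $w$, applies to $\cN_{I'}$ and $\cN_{I''}$. Writing $\|\cdot\|_1$ for the total variation of a measure, we arrive at the main result of this section.

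\paragraph{Proposition 3.1} {\it The counting function has the decomposition (3.6). Its terms satisfy (3.5), (3.11) and, in the interior of $\Omega$,
$$\|\partial_a\Phi_I\|_1\lesssim V_I,\qquad\|(\partial_b-q_I\partial_a)\Phi_I\|_1\lesssim|I|\,V_I. \eqno(3.13)$$}

\section{The Variance of the Counting Function}

\subsection{The Smooth Part}

We need the classical short time formula (compare [8], [12]), and we recall its derivation in order to see that it is uniform in $h$. Let $F$ be even, with $\hat F\in C_c^\infty(-t_0,t_0)$. By finite speed of propagation, the value at $(z,z)$ of the kernel of $F(\sqrt{-\Delta})$ on $D_h$ depends only on the ball of radius $t_0$ about $z$. For $h$ in a compact set, choose $t_0\le1$ so small that every such ball is isometric to a ball in the plane, in a half-plane, or in an infinite sector or cone. We also take $t_0$ smaller than the length of any closed geodesic.

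The free kernel integrated over $D_h$, together with the image terms integrated over the perpendicular strips along the sides, gives $\int_0^\infty F\,dM_h$. What remains at a corner is the integral, over the infinite sector or cone, of its kernel minus these terms. The integrand has bounded support whenever $\hat F$ does, and the integral is unchanged by dilations of $F$. As a functional of $\hat F$ it is therefore an even distribution homogeneous of degree zero, that is, a constant. Thus
$$\sum_jF(\lambda_j)=\int_0^\infty F\,dM_h+c\,F(0),$$
where $c$ depends only on the angles and the boundary condition. The choice $F=1_{[-\lambda,\lambda]}*\rho_t$ gives
$$R_h*\rho_t(\lambda)=O(1),\qquad\lambda\ge1, \eqno(4.1)$$
uniformly for $h$ in the compact set and for $t$ in a compact subset of $(0,t_0]$.

\subsection{An Averaging Inequality}

Consider the sectors of one level, with length comparable to $w$. Suppose that $f_I(a,b)$ are compactly supported functions in the plane such that
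$$|f_I|\lesssim A_I,\qquad\|\partial_af_I\|_1\lesssim V_I,\qquad\|(\partial_b-q_I\partial_a)f_I\|_1\lesssim wV_I. \eqno(4.2)$$
The difference between $f_I$ and its translate by $s(-q_I,1)$ has $L^1$ norm $O(|s|wV_I)$. Its squared $L^2$ norm is therefore $O(|s|wA_IV_I)$. We average over $|s|\le1/\mu$ and use Plancherel's theorem. We do the same for translations along the two axes, using $\|\nabla f_I\|_1\lesssim V_I$. This gives, for all $\mu,\nu>0$,
$$\int_{|\zeta_2-q_I\zeta_1|\ge\mu}|\hat f_I|^2d\zeta\lesssim\frac{wA_IV_I}\mu,\qquad\int_{|\zeta|\ge\nu}|\hat f_I|^2d\zeta\lesssim\frac{A_IV_I}\nu. \eqno(4.3)$$

On the annulus $\nu\le|\zeta|\le2\nu$ introduce the weights
$$W_I(\zeta)=1+\frac{|\zeta_2-q_I\zeta_1|}{\nu w}.$$
We have $\sum_IW_I^{-1}\lesssim\cL$. Indeed, there are $O(1/w)$ points $q_I$, and they are $\gtrsim w$ apart. If $|\zeta_1|\ge\nu/4$ the sum is therefore dominated by a harmonic sum, while otherwise each weight is $\gtrsim1/w$.

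Next, split the annulus according to the dyadic size $\mu$ of $|\zeta_2-q_I\zeta_1|$. There are $O(\cL)$ values of $\mu$ between $\nu w$ and $4\nu$, and (4.3) gives
$$\int_{\nu\le|\zeta|\le2\nu}W_I|\hat f_I|^2d\zeta\lesssim\cL A_IV_I/\nu.$$
The Cauchy--Schwarz inequality with the weights $W_I$ now yields:

\paragraph{Proposition 4.1} {\it If (4.2) holds for the sectors of one level, then for every $\nu>0$,
$$\int_{\nu\le|\zeta|\le2\nu}\Big|\sum_I\hat f_I\Big|^2d\zeta\lesssim\frac{\cL^2}\nu\sum_IA_IV_I. \eqno(4.4)$$}

\subsection{Proof of Theorem 1.2}

We may assume that $\Lambda$ is large. Under (1.11), the set $h_1\le h\le h_2$, $\Lambda/2\le\lambda\le3\Lambda$ corresponds to a compact set of points $P=(a,b)$ which does not depend on $\Lambda$. On this set $\Lambda^{-1}d\lambda\,dh$ is comparable to $da\,db$. Choose a smooth function $\chi$ which equals $1$ there and has compact support in the cone. Define
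$$(S\Phi)(P)=\int_{|u|\le\Lambda/2}\rho_\tau(u)\,\Phi\big((1+u/\Lambda)^{-2}P\big)\,du,$$
where $\tau>0$ is so small that $\tau\sqrt a\le t_0$ on the support of $\chi$. Take $\Omega$ large enough to contain in its interior all the dilates of this support which occur here.

In the variables $(\lambda,h)$ we have $S\cN=N_h*\rho_{\tau\sqrt a}(\lambda)+O(1)$. By (4.1) this equals $M_h(\lambda)+O(1)$. Hence (3.6) gives
$$\chi R=\Psi+O_{L^2}(1),\qquad\Psi=\sum_If_I,\qquad f_I=\chi\,(\Phi_I-S\Phi_I). \eqno(4.5)$$
By (3.5), (3.11) and the rapid decay of $\rho$, we have $|f_I|\lesssim A_I$, where
$$A_I=m_I\cL^3\quad(I\mbox{ terminal}),\qquad A_I=\cL^2\quad(I\mbox{ non-terminal}).$$
Dilations preserve directions, so $S\Phi_I$ also satisfies (3.13) on the support of $\chi$. A derivative falling on $\chi$ contributes $O(A_I)$, and $A_I\lesssim|I|V_I$. Thus (4.2) holds.

By (3.7) and (3.12), $\sum A_IV_I$ is $O(\Lambda^2\cL^7)$ on the terminal level, and $O(\Lambda^2\cL^5)$ on each of the other $O(\cL)$ levels. Proposition 4.1 and the triangle inequality give
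$$\int_{\nu\le|\zeta|\le2\nu}|\hat\Psi|^2d\zeta\lesssim\frac{\Lambda^2\cL^9}\nu,\qquad\nu>0. \eqno(4.6)$$
Split $\Psi=\Psi_0+\Psi_1$ into its parts with frequencies below and above $\nu=\Lambda/|u|$. Summing (4.6) dyadically,
$$\|\Psi_1\|^2_{L^2}\lesssim\Lambda|u|\cL^9,\qquad(u/\Lambda)^2\,\|\nabla\Psi_0\|_{L^2}^2\lesssim\Lambda|u|\cL^9.$$
A shift of $\lambda$ at fixed $h$ moves $P$ with speed $O(1/\Lambda)$, and its Jacobian is bounded above and below. The increments of $\Psi_0$ and $\Psi_1$ therefore both satisfy (1.7). In view of (4.5), Theorem 1.2 is proved.

We shall use it in the following form. Integrate the increments against $\rho_T(u)$ and apply Minkowski's inequality. The range $|u|>\Lambda/2$ contributes $O(1)$, because $R_h$ grows polynomially. For $T\ge1$ we obtain
$$\frac1\Lambda\int_{h_1}^{h_2}\!\!\int_\Lambda^{2\Lambda}|R_h-R_h*\rho_T|^2\,d\lambda\,dh\lesssim\Big(1+\frac\Lambda T\Big)\cL^9. \eqno(4.7)$$

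\section{The Contribution of the Periodic Orbits}

In this section $h$ is fixed and is omitted from the notation, $\lambda$ is large, and $1\le T\le(\log\lambda)^{13}$. Put
$$f(u)=\int_u^\infty(\rho_T-\rho_{t_0}),\qquad F(\mu)=f(\mu-\lambda)+f(-\mu-\lambda).$$
The function $f$ decays rapidly, uniformly in $T$. The operator $F(\sqrt H)$ is an integral of $\cos(t\sqrt H)$ over $t_0/2\le|t|\le T$, with a bounded weight. By (4.1) and (1.1),
$$R*\rho_T(\lambda)=\frac1{|G|}\sum_{\sigma\in G}e(\sigma)\Tr\big(\sigma F(\sqrt H)\big)+O(1). \eqno(5.1)$$
We write $d(z)$ for the distance from $z$ to $\Sigma$, and we use the scales
$$\eps=10^{-3},\qquad\delta=\lambda^{-1/2},\qquad r_1=\lambda^{-1/2+3\eps},\qquad r_2=\lambda^{-1/3}.$$
A quantity is {\it negligible} if it is $O(\lambda^{-k})$ for every $k$. For functions in the plane this refers to all Schwartz seminorms.

\subsection{Wave Packets}

We first recall the bound (see [3])
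$$\sum_{|\lambda_j-\mu|\le1}|u_j(z)|^2\lesssim1+\mu,\qquad z\in X,\quad\mu\ge0, \eqno(5.2)$$
for orthonormal eigenfunctions of $X$. By finite speed of propagation it reduces to the infinite cone of angle $2\pi n$. There the spectral density at radius $r$ is $(\mu/2\pi n)\sum_{k\in\mathbb Z}J_{|k|/n}(\mu r)^2$, and $\sum_{k\ge0}J_{\nu+k}^2\le1$ for $\nu\ge0$.

Fix a real smooth function $g$ supported in the unit disc, with $\|g\|_{L^2}=1$. For $d(z)\ge r_2$ and $\xi\in\mathbb R^2$ define
$$\phi(z+s)=\phi_{z,\xi}(z+s)=\delta^{-1}g(s/\delta)e^{i\xi\cdot s}.$$
By Plancherel's theorem, $(2\pi)^{-2}\iint\langle\cdot,\phi\rangle\phi\,dz\,d\xi$ is multiplication by a function with values in $[0,1]$ which equals $1$ where $d\ge2r_2$. Hence (5.2) gives
$$\Tr\big(\sigma F(\sqrt H)\big)=\frac1{(2\pi)^2}\iint\langle F(\sqrt H)\phi,\sigma\phi\rangle\,dz\,d\xi+O(\lambda r_2^2). \eqno(5.3)$$
Since $\|(H-|\xi|^2)^k\phi\|\lesssim(|\xi|\delta^{-1}+\delta^{-2})^k$ for each $k$, we may restrict $\xi$ to the shell $||\xi|-\lambda|\le\lambda^{1/2+\eps}$ with a negligible error. The area of this shell is $O(\lambda^{3/2+\eps})$. We denote the direction of $\xi$ by $\theta$, and we use coordinates $(s_1,s_2)$ with the first axis along $\theta$. Three facts will be needed.

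\medskip
(a) {\it Motion in the plane.} Let $\lambda^{1/2}\le B\le\lambda^{0.65}$. Suppose that $\hat\psi(\zeta)$ is negligible outside $|\zeta_1-|\xi||\le\lambda^{1/2+\eps}$, $|\zeta_2|\le B$. For $|t|\le4T$, up to a negligible error, $e^{-it\sqrt{H_0}}\psi$ is the convolution of $\psi$ with a kernel which is negligible outside
$$|s_1-t|\le\delta,\qquad|s_2|\le\lambda^\eps\big(B^{-1}+|t|B/\lambda\big). \eqno(5.4)$$
To see this, insert a smooth cutoff to the doubled frequency box and rescale the box to unit size. The derivatives of $t(|\zeta|-\zeta_1)$ are then $O(1)$ in the first variable and $O(|t|B^2/\lambda)$ in the second. Integration by parts gives (5.4). For $\phi$ itself we may take $B=\lambda^{1/2+\eps}$.

(b) {\it Transfer to $X$.} Let $\pi$ be a map from an open plane set $U$ to $X\setminus\Sigma$ which is locally a translation. Suppose that for $|t|\le T$ the wave $\cos(t\sqrt{H_0})\psi$ is negligible outside a subset of $U$ of diameter $O(T)$ and at distance at least $1/\lambda$ from $\partial U$. Cut the wave off near this subset and sum over the preimages under $\pi$, whose number is polynomially bounded. The result solves the wave equation on $X$ up to a negligible error. By Duhamel's formula it differs negligibly from the exact solution with the same data.

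(c) {\it A general bound.} Let $\psi$ be as in (a). Suppose that it is negligible outside a set which lies within $o(r_2)$ of $z$ and has extent $O(\delta)$ along $\theta$. Then, up to a negligible error,
$$\langle|F|(\sqrt H)\psi,\psi\rangle\lesssim\frac\delta{d(z)}\|\psi\|^2. \eqno(5.5)$$
Indeed, choose an integrable function $E$ with $E(u)\ge(1+u^2)^{-1}$ and with $\hat E$ supported in $[-1,1]$. Let $d'=c\,d(z)$, where $c>0$ is so small that the disc of radius $2d'$ about $z$ is Euclidean. Then $|F(\mu)|\lesssim E(d'(\mu-\lambda))+E(d'(-\mu-\lambda))$. The Fourier transform of this majorant is $O(1/d')$ and is supported in $|t|\le d'$. For these times the propagation is Euclidean, and by (5.4) the product $\langle\cos(t\sqrt H)\psi,\psi\rangle$ is negligible unless $|t|\lesssim\delta$. This proves (5.5).

\medskip
In particular, by the Cauchy--Schwarz inequality, the integrand in (5.3) is $O(\delta/d(z))$. We call $(z,\theta)$ {\it regular} if the geodesic through $z$ with direction $\theta$ stays at distance greater than $r_1$ from $\Sigma$ for $|t|\le2T$.

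\subsection{The Regular Packets}

If $(z,\theta)$ is regular, the rectangle $|s_1|<2T$, $|s_2|<r_1$ maps to $X\setminus\Sigma$ with $0\mapsto z$. By (a) and (b), the integrand in (5.3) is, up to a negligible error, a sum of Euclidean scalar products, one for each preimage of $\sigma z$ in this rectangle.

First let $\sigma$ be the identity. A preimage $v$ contributes
$$I(v,\xi)=\langle F(\sqrt{H_0})\phi,\phi(\cdot-v)\rangle.$$
This is negligible for $v=0$, since only times $|t|\ge t_0/2$ occur. If $v\ne0$, the segment from $0$ to $v$ projects to a closed geodesic. Thus the non-zero preimages are exactly those vectors $kv_C$, with $z\in C$ and $k\in\mathbb Z\setminus\{0\}$, which lie in the rectangle.

By Plancherel's theorem $|I(v,\xi)|\lesssim\delta$. By (a), $I(v,\xi)$ is negligible unless $v$ lies in the rectangle, which confines $\theta$ to within $O(r_1)$ of the direction of $\pm v$. Hence $\int|I(v,\xi)|d\xi\lesssim\lambda^{1/2+4\eps}$.

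If $z\in C$ is at distance at least $r_2$ from $\partial C$, all these directions are regular. We may then integrate over all $\xi$. Fourier inversion shows that $(2\pi)^{-2}\int I(v,\xi)d\xi$ is the value at $v$ of the convolution kernel of $F(\sqrt{H_0})$, namely
$$\frac1{2\pi}\int_0^\infty F(\mu)J_0(\mu|v|)\mu\,d\mu=\frac{\sqrt\lambda\,\hat\rho(|v|/T)}{\sqrt2\,(\pi|v|)^{3/2}}\cos\Big(\lambda|v|-\frac{3\pi}4\Big)+O(1). \eqno(5.6)$$
Here we have integrated by parts, and used the asymptotics of $J_1$ and the inequality $|v|>t_0$. The remaining points of $C$ occupy an area $O(Tr_2)$. By (1.2), the regular packets therefore contribute to (5.3)
$$\sqrt\lambda\sum_C\sum_{k\ge1}\frac{\sqrt2\,|C|\,\hat\rho(k\ell_C/T)}{(\pi k\ell_C)^{3/2}}\cos\Big(k\ell_C\lambda-\frac{3\pi}4\Big)+O(T^3r_2\lambda^{1/2+4\eps}). \eqno(5.7)$$

Now let $\sigma$ be different from the identity. The frequency of $\sigma\phi$ is the image of $\xi$ under the linear part of $\sigma$. The Euclidean products are therefore negligible unless $\sigma$ is a reflection and $\theta$ is within $r_1$ of its axis, say the horizontal one. A path from $z$ to $\sigma z$ must then cross a horizontal side of $D$. So $\sigma z$ has a preimage in the rectangle only if the ordinate of $z$ in $D$ is within $O(Tr_1)$ of that of a horizontal side. By (5.5) the total contribution is
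$$\lesssim\lambda^{3/2+\eps}\,r_1\cdot Tr_1\cdot\delta/r_2\lesssim\lambda^{1/3+8\eps}. \eqno(5.8)$$

\subsection{The Packets which Meet a Corner}

Fix $\theta$. If $(z,\theta)$ is not regular, then $z$ lies on a geodesic of length at most $2T$ and direction $\pm\theta$ which starts on one of the circles $d=r_1$. These circles have total length $O(r_1)$. Along such a geodesic, $\int dt/\max\{d,r_2\}\lesssim T\log\lambda$. Hence the integral of $1/d(z)$ over the non-regular $z$ with $d(z)\ge r_2$ is $O(r_1T\log\lambda)$. It follows that for any set $\Theta$ of directions,
$$\iint_{\mathrm{non\mbox{-}regular},\ \theta\in\Theta}\frac\delta{d(z)}\,dz\,d\xi\lesssim|\Theta|\,\lambda^{1/2+5\eps}. \eqno(5.9)$$
This is slightly larger than the main term, so we must gain a power of $\lambda$.

Call $\theta$ {\it resonant} if it is within $r_2$ of a coordinate axis, or if some saddle connection has its holonomy in the rectangle
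$$\Pi=\{|s_1|\le10T,\ |s_2|\le2r_2\}.$$
The resonant directions have measure $O(T^2r_2)$. By (5.9) they contribute $O(\lambda^{1/5})$.

Suppose that $\theta$ is not resonant, and that the geodesic from $z$ reaches the circle of radius $r_1$ about $p\in\Sigma$. Let $\tilde\Pi$ be the part of the tangent cone at $p$ which lies over $\Pi$. The exponential map is defined on $\tilde\Pi$, and it sends only the apex to $\Sigma$. The geodesic lifts to $\tilde\Pi$, so $z$ is the image of a point with coordinates $s^*$, where $r_2/2\le|s_1^*|\le3T$ and $|s_2^*|\le r_1$.

No point with coordinates $s\ne s^*$, $|s_1|\le5T$, $|s_2|\le r_2$, is mapped to $z$. Otherwise we could lift the segment from $z$ to $p$ starting at that point. The lift would stay in $\tilde\Pi$ and end at a preimage of $p$ with coordinates $s-s^*\neq0$, which is impossible.

Regard $\phi$ as a packet in the plane centred at $s^*$, and move it to the line $s_1=0$ by setting $\psi=e^{is_1^*\sqrt{H_0}}\phi$. Let $r_0=\lambda^{-0.6}$. Take a smooth partition of unity $\chi_++\chi_-+\chi_0=1$ in the variable $s_2/r_0$, with $\chi_\pm$ supported in $\pm s_2\ge r_0$ and $\chi_0$ supported in $|s_2|\le2r_0$. Then
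$$\phi=\phi_++\phi_-+\phi_0,\qquad\phi_j=e^{-is_1^*\sqrt{H_0}}(\chi_j\psi). \eqno(5.10)$$
Fact (a) applies to $\chi_j\psi$ with $B=\lambda^{0.65}$. For $|t|\le4T$, the wave $e^{-it\sqrt{H_0}}(\chi_j\psi)$ is therefore negligible outside
$$|s_1-t|\le3\delta,\qquad|s_2|\le\lambda^{-0.34}. \eqno(5.11)$$
In particular each $\phi_j$ is concentrated within $o(r_2)$ of $s^*$. Thus (5.10) can be regarded as a decomposition on $X$, and (c) applies to its terms.

For $|t|\le\lambda^{-0.3}$, the transverse displacement in (5.4) is less than $r_0/2$. During this time $e^{-it\sqrt{H_0}}(\chi_\pm\psi)$ is negligible outside $\pm s_2\ge r_0/2$. For the other times, (5.11) keeps it away from the line $s_1=0$. It is thus negligible within $r_0/4$ of the half-line $\{s_1=0,\ \pm s_2\le0\}$ for all $|t|\le4T$.

The interior of $\Pi$ slit along this half-line lifts to $\tilde\Pi$, and so it maps to $X\setminus\Sigma$ with $s^*\mapsto z$. Hence (b) applies to $\phi_\pm$. For $t_0/2\le|t|\le T$ the wave $\cos(t\sqrt{H_0})\phi_\pm$ has left $s^*$, and it meets no other preimage of $z$. Therefore $\langle F(\sqrt H)\phi_\pm,\phi\rangle$ is negligible. If $\sigma$ is not the identity, the frequency of $\sigma\phi$ differs from $\xi$ by $\gtrsim\lambda r_2=\lambda^{2/3}$, which is much larger than $B$. So $\langle F(\sqrt H)\phi_\pm,\sigma\phi\rangle$ is negligible as well.

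Finally, the one-dimensional Sobolev inequality in $s_2$ gives
$$\|\phi_0\|^2\lesssim r_0\sup_{s_2}\|\psi(\cdot,s_2)\|^2\lesssim r_0\|\psi\|\,\|\partial_{s_2}\psi\|\lesssim r_0/\delta=\lambda^{-0.1}.$$
By (5.5) and the Cauchy--Schwarz inequality, the integrand in (5.3) is $O(\lambda^{-0.05}\delta/d(z))$. By (5.9) the non-resonant directions contribute $O(\lambda^{0.45+5\eps})$. Collecting this bound, the resonant contribution, (5.1), (5.3), (5.7) and (5.8), we obtain:

\paragraph{Proposition 5.1} {\it For every $h>0$, uniformly for $1\le T\le(\log\lambda)^{13}$,
$$R_h*\rho_T(\lambda)=\sqrt\lambda\sum_\omega\hat\rho(\omega/T)\,c_h(\omega)\cos\Big(\omega\lambda-\frac{3\pi}4\Big)+O(\lambda^{0.46}). \eqno(5.12)$$}

\section{The Series Representation}

We now prove Theorem 1.1. It suffices to consider $h$ in a fixed interval $[h_1,h_2]$, and to prove (1.5) for the means over $[\Lambda,2\Lambda]$ with $\Lambda=2^n$.

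\subsection{Convergence in Mean Square}

Take $T=n^{12}$. By (4.7), the integral over $h$ of the mean square of $(R_h-R_h*\rho_T)/\sqrt\lambda$ is $O(n^{-3})$. This is summable, so the mean square tends to zero for almost every $h$. By Proposition 5.1, it remains to estimate the part of the sum in (5.12) with $T_0<\omega\le T$. We show that for almost every $h$ its mean square is $O(1/T_0)+o(1)$ as $n\to\infty$.

Let $i$ run over the pairs $(C,k)$ on the unstretched surface $X$, and put $v_i=kv_C=(x_i,y_i)$ and $A_i=|C|$. The corresponding term has frequency $\omega_i=(x_i^2+h^2y_i^2)^{1/2}$ and coefficient $O(A_i|v_i|^{-3/2})$. The mean square in question is therefore
$$\lesssim\sum_{T_0\lesssim|v_i|,|v_j|\lesssim T}\frac{A_iA_j}{|v_i|^{3/2}|v_j|^{3/2}}\min\Big\{1,\frac1{\Lambda|\omega_i-\omega_j|}\Big\}. \eqno(6.1)$$
Call $i$ and $j$ {\it close} if $v_j$ is within $\Lambda^{-1/4}$ of one of the four vectors $(\pm x_i,\pm y_i)$.

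If $i$ and $j$ are not close, then $\omega_i^2-\omega_j^2=\alpha+\beta h^2$ with $|\alpha|+|\beta|\ge\Lambda^{-1/2}$. Bounding the minimum in (6.1) by $(\Lambda|\omega_i-\omega_j|)^{-1/2}$, we see that its integral over $h$ is $O(T^{1/2}\Lambda^{-1/4})$. There are $O(T^4)$ pairs, and $T^{9/2}\Lambda^{-1/4}$ is summable in $n$. For almost every $h$ these pairs therefore contribute $o(1)$.

For the close pairs we claim that
$$\sum_{j\ \mathrm{close\ to}\ i}A_j\lesssim1. \eqno(6.2)$$
Let $j\ne j'$ have holonomies near the same one of the four vectors. For large $\Lambda$ they belong to different cylinders, and $|v_j\times v_{j'}|\le cT\Lambda^{-1/4}$. If these cylinders intersect, they are not parallel, and a closed geodesic of the second one crosses the whole width of the first. This gives $A_j\le|v_j\times v_{j'}|$. Hence the cylinders with $A_j>cT\Lambda^{-1/4}$ are disjoint, and their total area is at most $|X|$. By (1.2) the others have total area $O(T^3\Lambda^{-1/4})$. This proves (6.2).

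By (6.2) and (1.2), the close pairs contribute $\lesssim\sum_{|v_i|\gtrsim T_0}|v_i|^{-3}\lesssim1/T_0$ to (6.1). This proves (1.5).

The partial sums in (1.5) thus form a Cauchy sequence for the mean square norm. Hence $\sum c_h(\omega)^2$ is finite, and the mean of $R_h^2/\lambda$ tends to $\frac12\sum c_h(\omega)^2$. This sum is positive because $X$ contains a cylinder. An integration by parts gives (1.6).

\subsection{The Limiting Distribution}

Group the cylinders of $X$ according to the absolute value $s\in[0,\infty]$ of their slope, and let $\ell_s$ be the shortest length in the group $s$. On $X_h$ the lengths in this group are constant multiples of $(1+s^2h^2)^{1/2}$, or of $h$ if $s=\infty$. These analytic functions of $h$ are linearly independent, as one sees from their branch points. Hence, for $h$ outside a countable set, every integer relation between the lengths holds separately within each group.

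For such $h$, the Kronecker--Weyl theorem shows that the sums over the different groups converge jointly in law to independent random variables $Y_s$ of mean zero. The cylinders of one group have total area at most $2|X|$, so $|Y_s|\lesssim\ell_s^{-3/2}$. By (1.5), $R_h(\lambda)/\sqrt\lambda$ converges in law to $Y=\sum_sY_s$, whose variance is $\frac12\sum c_h(\omega)^2$.

From (1.2),
$$\sum_{\ell_s\le T}\ell_s^{-3/2}\lesssim T^{1/2},\qquad\sum_{\ell_s>T}\ell_s^{-3}\lesssim T^{-1}.$$
Let $x$ be large and let $T$ be a small multiple of $x^2$. The groups with $\ell_s\le T$ then contribute at most $x/2$ to $|Y|$. Hoeffding's inequality for the remaining groups gives $\mathbb P(|Y|>x)\le2e^{-c'x^2T}\le e^{-cx^4}$. The proof of Theorem 1.1 is complete.

\section{Conclusion}

For the circle problem, the mean square exponent is due to Hardy [15], the analogue of (1.6) to Cram\'er [9], and the limiting distribution to Heath-Brown [17]. Almost periodic expansions like (1.5) were obtained for convex ovals by Bleher [4] and for Liouville surfaces by Bleher, Kosygin and Sinai [6]. Tails of order $e^{-cx^4}$ appear in [5]. All these results start from a description of the spectrum in terms of lattice points. The recent expansions of Riesz means in [10] also concern the integrable polygons.

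For general polygons, the classical remainder estimates are $O(\lambda)$ and $o(\lambda)$; see Fedosov [12] and Vassiliev [26]. Improvements under assumptions on the long time dynamics are surveyed in [20], and Riesz means are treated by Frank and Larson [13]. To our knowledge, neither the true order of the remainder nor its distribution had been found for a non-integrable polygon or for a translation surface of higher genus.

Sums over cylinders such as (1.5) have been used by physicists since the work of Richens and Berry [25]. Semiclassical arguments predict a variance which grows linearly with the length of the interval, and which saturates at the scale set by the shortest orbit [2], [7]. Theorem 1.2 proves the predicted upper bound up to logarithms, and Theorem 1.1 proves the saturation. The contribution of a cylinder to the wave trace at a fixed time was computed rigorously by Hillairet [18]. Proposition 5.1 is a version of that result in which the time grows with $\lambda$.

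Several of our tools come from elsewhere. Averaging a lattice point error over parameters goes back to Kendall [21]. Monotone dependence on a stretching parameter was used to study eigenfunctions by Hassell [16], and by Li and Zworski [22]. The finite dimensional space of corner singularities (2.2) also underlies the Krein formula of Hillairet and Kokotov [19]. The iteration (3.2) is a standard device for matrices of low displacement rank; see [1]. Proposition 4.1 is a discrete velocity averaging lemma in the sense of [14]. The new step is to combine these tools through (1.9). This controls the eigenvalues on scales where a trace formula would have to include trajectories with very many diffractions.

We leave the following questions open.

1. Theorem 1.1 holds for almost every $h$. We do not know whether it holds for every $h$, and in particular whether it holds for the L-shaped union of three unit squares.

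2. Proposition 2.1 applies to the unfolding of any rational polygon, including the rhombus and the hexagon which arise from mixed problems in the equilateral triangle. Stretching destroys the reflection symmetries of these unfoldings, so our averaging argument does not cover such polygons.

3. It would be interesting to remove the logarithms from (1.7), and to prove a matching lower bound on the scale of the mean spacing.

\end{document}
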